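\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\title{Convergence and bubbling for the stochastic $Q$-curvature flow}
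\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of the volume-normalized stochastic $Q$-curvature flow in every even dimension, for every value of the total $Q$-curvature and every subcritical noise strength. The flow is global, and it is unique among stationary solutions in both directions of time. If the total curvature is below that of the round sphere, the flow converges exponentially fast to the Polyakov--Liouville measure. At equality it is null recurrent and forms a bubble, which converges in law to the Liouville quantum sphere. Above the threshold the volume almost surely concentrates, exponentially fast, on a bounded number of points. Brendle's sufficient condition for convergence of the deterministic flow is thus necessary and sufficient in the presence of noise.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
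\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of even dimension $n$, with volume measure $dx$ and distance $d$. We write $P$ for its critical GJMS operator and $Q$ for its $Q$-curvature. On a surface these are $-\Delta$ and the Gauss curvature. The metric $e^{2\phi}g$ has volume measure $\omega=e^{n\phi}dx$ and $Q$-curvature $e^{-n\phi}(Q+P\phi)$, so the total curvature $Q(1)=\int Q\,dx$ depends only on the conformal class. For the round sphere it equals $Q_r(1)=(4\pi)^{n/2}(n/2-1)!$. Our only standing geometric assumption is
\begin{enumerate}
\item[(A1)] $P\ge0$, and the kernel of $P$ consists of the constants.
\end{enumerate}
The integral of $h$ against a measure $\omega$ is denoted by $\omega(h)$.

\subsection{The $Q$ flow}

Fix a positive $f\in C^\infty(M)$. The normalized $Q$ flow is
\[
\partial_t\phi_t=-e^{-n\phi_t}(Q+P\phi_t)+\frac{Q(1)}{\omega_t(f)}\,f\;.
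\]
For $n=2$ and constant $f$ this is the normalized Ricci flow. Brendle (\cite{Bre03}) proved that it converges from every initial metric, provided that
\begin{enumerate}
\item[(A2)] $Q(1)<Q_r(1)$.
\end{enumerate}
Without (A2) the outcome depends on the data. On $S^4$ the flow converges when $f$ is constant (\cite{Bre06}), but for other $f$ it can concentrate into a round bubble (\cite{MS06}). Above the threshold, metrics of constant $Q$-curvature still exist unless $Q(1)/Q_r(1)$ is an integer (\cite{DM08,Ndi07}), while some flow lines blow up (\cite{FR}).

\subsection{Langevin flow}

Dub\'edat and Shen (\cite{DS22}) perturbed the two-dimensional flow by a noise which is white for the evolving metric, and Piazza (\cite{Pia25}) did so in all even dimensions. Tested against $h\in C^\infty(M)$, the equation reads
\begin{equation}\label{nqf}
d\omega_t(h)=-n\Big(\int(\phi_tPh+\rho Qh)\,dx-\rho Q(1)\frac{\omega_t(fh)}{\omega_t(f)}\Big)dt+n\sigma\|h\|_{L^2(\omega_t)}\,dB^h_t\;.
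\end{equation}
Here $\sigma>0$ and $\rho>0$. The flow called NQF in \cite{Pia25} has $\rho=1$, while Liouville conformal field theory corresponds to $\rho=1+\gamma^2/2n$, with $\gamma$ as follows. Set
\[
a_n=\frac2{Q_r(1)}\;,\quad\gamma^2=\frac{n^2a_n\sigma^2}2\;,\quad p=\frac{2\rho Q(1)}{n\sigma^2}\;,\quad p_c=\frac{2n}{\gamma^2}\;,\quad\kappa=\frac p{p_c}=\frac{\rho Q(1)}{Q_r(1)}\;.
\]
We always assume $\gamma^2<2n$, which is the range of noise strengths in \cite{DS22,Pia25}. Up to a constant, $n\phi_t=\gamma\psi_t$ where $\psi_t$ is a log-correlated field, and $\omega_t$ is its Gaussian multiplicative chaos (GMC).

The total volume $V_t=\omega_t(1)$ is a squared Bessel process which dies in finite time. The geometry is carried by the probability measure $m_t=\omega_t/V_t$. We run it in the clock $\frac{n^2\sigma^2}2\int dt/V_t$, which tends to infinity at the extinction time. Write $\langle h,h'\rangle_E=a_n\int hPh'\,dx$. By It\^o's formula,
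\begin{equation}\label{flow}
\begin{gathered}
dm_t(h)=b_h(m_t)\,dt+\sqrt{2\Var_{m_t}(h)}\,dB^h_t\;,\\
b_h(m)=-\frac1\gamma\langle\psi,h\rangle_E-\frac{2\rho}{n\sigma^2}\int Qh\,dx+p\,\frac{m(fh)}{m(f)}\;,
\end{gathered}
\end{equation}
where $\psi$ is the field whose normalized chaos is $m$. The flow of \cite{DS22}, and the flow LQF of \cite{Pia25} with a constant prescribing function, also reduce to \eqref{flow}, with $f=1$. The natural symmetrizing measure $\pi$ is the law of $m$ when the Gaussian law of $\psi$ is weighted by $\omega(f)^p$. For $f=1$ it is the Polyakov--Liouville measure of \cite{DHKS} at unit volume. It can have infinite mass.

\subsection{Weak solutions and their long-time behavior}

Let $\CP$ be the space of probability measures on $M$, with the Wasserstein-1 distance $\dist$. Let $M_K\subset\CP$ consist of the measures supported on at most $K$ points, so that $M_0=\emptyset$. Our state space is
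\[
\CX=\CP\setminus M_K\;,\qquad K=\max(0,\lfloor\kappa\rfloor)\;.
\]

\begin{definition}
A law on $\CP$ is \emph{admissible} if it is absolutely continuous with respect to $\pi$, or equivalently to the law of the normalized GMC. A \emph{stationary solution} is a measure on $C([0,T],\CX)$, with all one-time marginals equal to $\pi$, under which both $(m_t)$ and $(m_{T-t})$ satisfy \eqref{flow} for all $h$, each in its own filtration.
\end{definition}

Weak solutions were constructed in \cite{DS22} for $n=2$, and in \cite{Pia25} for locally conformally flat manifolds with $\kappa<1$. Neither paper proves uniqueness, and their long-time results concern the total volume. Convergence to equilibrium is mentioned as a further question at the end of \cite{Pia25}. We first show that there is a canonical global flow for every $\kappa$.

\begin{theorem}\label{wellposed}
There is a $\pi$-symmetric diffusion on $\CX$ with infinite lifetime which solves \eqref{flow} from every admissible initial law. Started from $\pi$, it is the only stationary solution. In particular it is the only conservative $\pi$-symmetric Markov solution.
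\end{theorem}

To describe bubbles we need the quantum sphere. Let $\Psi$ be the log-correlated Gaussian field on $\R^n$ with average zero on the unit ball. Let $l(y)$ be the average of $\log|y-\cdot|$ on that ball, and let $\mathbf e$ be a unit vector. Put
\begin{equation}\label{sphere}
\omega_\infty(dy)=|y|^{-\gamma^2}|y-\mathbf e|^{-\gamma^2}e^{\gamma^2(3-p_c)l(y)}\,e^{\gamma\Psi(y)-\frac{\gamma^2}2\E\Psi(y)^2}dy\;.
\end{equation}
The \emph{unit volume quantum sphere} is the law of $\omega_\infty/\omega_\infty(1)$ under the probability measure weighted by $\omega_\infty(1)^{p_c-2}$. This is the Liouville measure with $\gamma$-insertions at $0,\mathbf e,\infty$, introduced in \cite{DKRV16} for $n=2$ and in \cite{Cer} for even $n$. For $n=2$ it agrees with the sphere of \cite{DMS21}, by \cite{AHS17}.

Given $m\in\CP$, sample $x_1,x_2$ independently from $m$. Take normal coordinates at $x_1$, rotated and dilated so that $x_2$ becomes $\mathbf e$, by a measurable rule depending only on $(x_1,x_2)$. We call the image of $m$ in $\R^n$ the \emph{blow-up} of $m$. Our main result is the following.

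\begin{theorem}\label{main}
Start the diffusion of Theorem \ref{wellposed} from any admissible law.
\begin{enumerate}
\item[(i)] If $\kappa<1$, then $\pi$ is finite and the generator has a spectral gap. The law of $m_t$ converges to $\pi/\pi(\CP)$ in total variation, exponentially fast if the initial density is in $L^2(\pi)$.
\item[(ii)] If $\kappa=1$, then $\pi$ is infinite. Almost surely $m_t$ visits every nonempty open subset of $\CP$ at arbitrarily large times. Nevertheless $\dist(m_t,M_1)\to0$ in probability, and the blow-up of $m_t$ converges in law to the unit volume quantum sphere.
\item[(iii)] If $\kappa>1$, then the spectrum of the generator is bounded away from zero. There is $c>0$ such that, almost surely,
\[
\dist(m_t,M_{\lfloor\kappa\rfloor})\le e^{-ct}\qquad\text{for all large }t\;.
\]
\end{enumerate}
\end{theorem}

For $\rho=1$ the flow therefore reaches an equilibrium exactly when (A2) holds. The limit in (ii) does not depend on $M$, $f$ or the initial law.

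The proofs rest on conditioning on $N$ points sampled from $m$. This replaces the weight $V^p$ by $V^{p-N}$, which is log-concave in $\psi$ once $N>p$. The Brascamp--Lieb inequality then shows that a function of small energy is nearly a function of the sample. Next we show that, however degenerate one sample is, a second one is well separated with probability bounded below. A well separated sample is summarized by a location and a scale, and the three cases become three behaviors of a one-dimensional Hardy inequality in the scale. We never use a maximum principle, which $P$ lacks for $n\ge4$.

Several ideas come from elsewhere. The Brascamp--Lieb inequality is used for diffusions in Hessian metrics in \cite{CLL20}, and related two-step samplers appear in \cite{GLL23,CKP26}. Our use of time reversal follows \cite{LZ88} and the theory of energy solutions (\cite{GP18}). Lemma \ref{coupling} is in the spirit of the coupling in \cite{HZ25}. The spaces $M_K$ play a central role in \cite{DM08}, and Lemma \ref{radon} is a probabilistic form of the improved Moser--Trudinger inequality used there. For $n=2$, the quantum sphere is known to arise statically from a GMC of large mass (\cite{DMS21,RV19}).

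Section \ref{measure} sets up the symmetrizing measure, and Section \ref{form} proves Theorem \ref{wellposed}. Section \ref{insertions} studies the conditional laws, and Section \ref{longtime} proves Theorem \ref{main}. Section \ref{discussion} contains examples and remaining questions. Some GMC estimates are deferred to Appendix \ref{appendix}.

\section{The symmetrizing measure}\label{measure}

We rescale $g$ so that $\diam M\le1$. Balls are closed and have radius at most $10$. The constants in $\lesssim$, $\asymp$ and $O(1)$ may depend on $(M,g),\gamma,\rho,f$ and on parameters fixed in the context. They never depend on balls, points, or the function being estimated.

\subsection{Gaussian objects}

Let $(e_j)_{j\ge1}$ be the nonconstant eigenfunctions of $P$, orthonormal for $\langle\cdot,\cdot\rangle_E$. Let $\mu$ be the law of $\psi=\sum\xi_je_j$, where the $\xi_j$ are independent standard Gaussians. Its covariance $k$ is the kernel of $(a_nP)^{-1}$, and $k+\log d$ is bounded (\cite{DHKS}). In fact $k+\log d$ is continuous on $M\times M$, because $(a_nP)^{-1}$ is a classical pseudodifferential operator of order $-n$ with isotropic principal symbol. We write $k\theta=\int k(\cdot,w)\,\theta(dw)$.

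Solve $a_nPh_Q=\frac{2\gamma\rho}{n\sigma^2}(Q-\overline Q)$, where a bar over a function denotes its average and $\overline{h_Q}=0$. We rename $\psi+h_Q$ as $\psi$ and put $\lambda=e^{-\gamma h_Q}dx$. Then
\[
b_h=-\gamma^{-1}\langle\psi,h\rangle_E+p\Big(\frac{m(fh)}{m(f)}-\overline h\Big)\;,\qquad
\omega(\psi)=\lim_{J\to\infty}\exp\Big(\sum_{j\le J}\big(\gamma\xi_je_j-\tfrac{\gamma^2}2e_j^2\big)\Big)\lambda\;.
\]
The limit exists almost surely, has full support and has no atoms. It satisfies $\omega(\psi+h)=e^{\gamma h}\omega(\psi)$ for each continuous Cameron--Martin function $h$, and simultaneously for all $h$ in the span of the $e_j$. We refer to \cite{DHKS,Sha16,BP} for these facts.

We put $V=\omega(1)$ and $m=\omega/V$. Let $\pi$ and $\pi_0$ be the images of $\omega(f)^p\mu$ and $V^p\mu$ under $\psi\mapsto m$. Then $\pi=m(f)^p\pi_0\asymp\pi_0$. These measures have full support in $\CP$. Indeed, their support contains a measure of full support and is invariant under the maps
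\[
\tau^h_sm=e^{sh}m/m(e^{sh})\;,\qquad h\in C^\infty(M),\ s\in\R\;.
\]

For $B=B(z,r)$, let $\upsilon_B$ be the uniform probability measure on $B$. Then $k\upsilon_B=-\log(d(z,\cdot)\vee r)+O(1)$, and so
\begin{equation}\label{kernel}
k(y,w)-k\upsilon_B(w)=\log_+\frac r{d(y,w)}+O(1)\;,\qquad y\in B,\ w\in M\;.
\end{equation}
With $\alpha=n+\gamma^2/2$, define
\[
\psi_B=\langle\psi,\upsilon_B\rangle\;,\qquad\zeta_B=r^\alpha e^{\gamma\psi_B}\;,\qquad\omega_B=\omega|_B/\zeta_B\;.
\]
We also need the exponents
\[
s_*=\frac\alpha{\gamma^2}=\frac{1+p_c}2\in(1,p_c)\;,\qquad\beta(s)=\alpha s-\frac{\gamma^2s^2}2=n+\frac{\gamma^2}2(s-1)(p_c-s)\;.
\]
The next lemma is proved in Appendix \ref{appendix}.

\begin{lemma}\label{gmc}
The following hold under $\mu$, where $B,B'$ are balls of radii $r,r'$.
\begin{enumerate}
\item[(a)] For $s\in(0,p_c)$ and $r'\le r$, we have $\E\,\omega_B(B')^s\lesssim(r'/r)^{\beta(s)}$. Each negative moment of $\omega_B(B)$ is bounded uniformly in $B$.
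\item[(b)] There are $\iota>0$ and random variables $\Lambda_B\ge1$ with $\E\Lambda_B\lesssim1$ such that $\omega_B(B)\ge\Lambda_B^{-1}$ and $\omega_B(B')\le\Lambda_B(r'/r)^\iota$ for all $B'$.
\item[(c)] If $A_0,\dots,A_K\subset M$ are at mutual distance at least $\eps\in(0,1)$ and $s\in(0,p_c)$, then $\E\prod_i\omega(A_i)^s\lesssim\eps^{-C}$.
\item[(d)] The field $\psi$ is almost surely a measurable function of $m$.
\end{enumerate}
\end{lemma}

By (d), the drift $b_h$ is defined $\pi$-almost everywhere. Summing (a) over annuli around $x\in B$ gives
\begin{equation}\label{singular}
\E\Big(\int_{B(x,2e^{-j}r)}\Big(\frac r{d(x,\cdot)}\Big)^{\gamma^2}d\omega_B\Big)^s\lesssim e^{-cj}\;,\qquad j\ge0,\quad0<s<p_c-1\;,
\end{equation}
because $\beta(s)>\gamma^2s$ in this range.

\begin{lemma}\label{radon}
If $K=0$ then $\pi$ is finite. If $K\ge1$ then $\pi(\dist(m,M_K)\ge\eps)\lesssim\eps^{-C}$. In both cases $\pi$ is a Radon measure on $\CX$, and $b_h\in L^2_{\rm loc}(\CX,\pi)$.
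\end{lemma}

\begin{proof}
The first claim is Lemma \ref{gmc}(a) with $B=M$. For the second, partition $M$ into $O(\eps^{-n})$ cells of diameter at most $\eps/10$. Call a cell heavy if its mass is at least $c\eps^{n+1}$, where $c$ is so small that the other cells carry mass at most $\eps/2$. Take a maximal family of heavy cells at mutual distance at least $\eps/10$. If it has at most $K$ members, then $\dist(m,M_K)<\eps$. Otherwise, for $K+1$ of its members,
\[
V^p\lesssim\eps^{-C}\prod_{i=0}^K\omega(A_i)^{p/(K+1)}\;.
\]
Since $p/(K+1)<p_c$, Lemma \ref{gmc}(c) and a union bound give the estimate. Both arguments still apply when $p$ is multiplied by a number slightly larger than $1$. The claim on $b_h$ thus follows from H\"older's inequality.
\end{proof}

\subsection{Sampling points}

An \emph{insertion} is a measure $\theta$ which is either a sum $\sum_{i\le N}\delta_{x_i}$ over distinct points or a positive multiple $s\upsilon_B$, and for which
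\[
q\coloneqq\theta(1)-p\ge0\;.
\]
We define a probability measure $\PP_\theta$ by
\[
\psi=\psi'+\gamma k\theta\;,\qquad\omega=e^{\gamma^2k\theta}\omega(\psi')\;,\qquad\PP_\theta(d\psi')\propto V^{-q}\mu(d\psi')\;,
\]
where again $V=\omega(1)$ and $m=\omega/V$. Here $V<\infty$ by \eqref{singular}, and $V$ has all negative moments since $k$ is bounded below. When $\theta=\sum\delta_{x_i}$ we write $\PP_x$.

The Girsanov formula for GMC (see \cite{BP,DKRV16}) states that
\begin{equation}\label{girsanov}
\pi_0(dm)\,m^{\otimes N}(dx)=\nu_N(dx)\,\PP_x(dm)\;,\qquad\nu_N=Z_N\lambda^{\otimes N}\;,
\end{equation}
where $Z_N$ is the correlation function
\[
Z_N(x)=e^{\gamma^2\sum_{i<j}k(x_i,x_j)}\,\E_\mu\Big(\int e^{\gamma^2k\theta}d\omega\Big)^{p-N}\;.
\]
For $N\ge p$ the expectation is bounded, so
\begin{equation}\label{crude}
Z_N(x)\lesssim\big(\min_{i\ne j}d(x_i,x_j)\big)^{-\gamma^2N^2/2}\;.
\end{equation}
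Formula \eqref{girsanov} also holds for $N<p$ whenever $Z_N$ is finite. For a function of $m$ and of sample points, $\|\cdot\|$ denotes the norm in $L^2(\pi_0(dm)\,m^{\otimes N}(dx))$.

\subsection{Integration by parts}

Let $\CC$ be the algebra of functions $F=\Phi(m(h_1),\dots,m(h_l))$, with $\Phi$ and the $h_i$ smooth, which have compact support in $\CX$. Put
\[
DF=\sum_i\partial_i\Phi\,h_i\;,\qquad\CL F=\sum_{i,j}\partial_{ij}\Phi\,\Cov_m(h_i,h_j)+\sum_i\partial_i\Phi\,b_{h_i}\;.
\]
The maps $\tau^h_s$ preserve $\CC$, and the derivative of $G\in\CC$ along them is $\partial_hG=\Cov_m(DG,h)$. On the field, $\tau_s^h$ is the shift by $s(h-\overline h)/\gamma$. Differentiating the Cameron--Martin formula, with domination provided by the proof of Lemma \ref{radon}, gives $\int(\partial_hG+Gb_h)\,d\pi=0$. Hence
\begin{equation}\label{ibp}
\CE(F,G)\coloneqq\int\Cov_m(DF,DG)\,d\pi=-\int G\,\CL F\,d\pi\;,\qquad F,G\in\CC\;.
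\end{equation}
We write $\CE(F)=\CE(F,F)$, and $\CE_0\asymp\CE$ for the same form with $\pi_0$ in place of $\pi$.

We say that $F$ has \emph{weak gradient} $DF(m,y)$, a jointly measurable function, if the following holds. For every $J$ and almost every $(\xi_j)_{j>J}$, the function $F$ of $(\xi_1,\dots,\xi_J)$ lies in $W^{1,2}_{\rm loc}(\R^J)$, with
\[
\partial_{\xi_j}F=\gamma\Cov_m(DF,e_j)\;.
\]
This determines $DF\in L^2(m)$ up to a constant. Let $\CW$ be the space of $F\in L^2(\pi)$ with a weak gradient and $\CE(F)<\infty$. On each slice $\R^J$ the measure $\pi$ has a smooth positive density. So $(\CE,\CW)$ is closed, Markovian and strongly local, by the corresponding facts for $W^{1,2}_{\rm loc}$. Clearly $\CC\subset\CW$.

\section{Dirichlet form analysis}\label{form}

\subsection{Identification of the domain}

Recall the Brascamp--Lieb inequality (\cite{BL76}, Theorem 4.1). For a probability density proportional to $e^{-U}$ on $\R^J$ with $\nabla^2U>0$, it states that $\Var F\le\E\langle(\nabla^2U)^{-1}\nabla F,\nabla F\rangle$.

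\begin{lemma}\label{bl}
Let $\theta$ be an insertion.
\begin{enumerate}
\item[(a)] If $q>0$ and $F\in L^2(\PP_\theta)$ has a weak gradient on $\PP_\theta$-almost every slice, then $\Var_\theta F\le q^{-1}\E_\theta\Var_m(DF)$.
\item[(b)] If $Y=\psi_B-\psi_{B'}$, then $\E_\theta e^{s(Y-\E_\theta Y)}\le e^{s^2\Var_\mu(Y)/2}$ for all $s\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the coordinates of $\psi'$ beyond the first $J$. The conditional potential is $\frac12|\xi|^2+q\log V$. Its Hessian in a direction $h\in\operatorname{span}(e_1,\dots,e_J)$ is $\|h\|_E^2+q\gamma^2\Var_m(h)$. So the conditional variance of $F$ is at most the conditional mean of
\[
\sup_h\big\{2\gamma\Cov_m(DF,h)-\|h\|_E^2-q\gamma^2\Var_m(h)\big\}\le q^{-1}\Var_m(DF)\;.
\]
The law of $\psi'$ is equivalent to $\mu$, so its tail $\sigma$-field is trivial. Reverse martingale convergence as $J\to\infty$ gives (a).

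Keeping only the term $\|h\|_E^2$ shows in the same way that $\Var Y\le\Var_\mu Y$. This remains true after weighting $\PP_\theta$ by $e^{sY}$, which does not change the Hessian. Integrating twice in $s$ gives (b).
\end{proof}

For $F\in\CW$ and $N>p$, put $F_N(x)=\E_xF$. By \eqref{girsanov} this is the conditional expectation of $F$ given the sample. A $\mu$-null set of slices is $\PP_x$-null for almost every $x$. Integrating Lemma \ref{bl}(a) against $\nu_N$ therefore yields
\begin{equation}\label{sample}
\|F-F_N\|^2\le\frac{\CE_0(F)}{N-p}\;.
\end{equation}

\begin{proposition}\label{core}
$\CC$ is dense in $\CW$.
\end{proposition}

\begin{proof}
Let $N>\max(p,K)+1$. For $G\in L^2(\nu_N)$ put $\CI G(m)=\int G\,dm^{\otimes N}$. We claim that $\CI G$ lies in the closure of $\CC$, with
\begin{equation}\label{poly}
D\CI G(y)=\sum_{i=1}^N\int G|_{x_i=y}\,dm^{\otimes(N-1)}\;.
\end{equation}
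First let $G$ be a finite sum of products $h_1\otimes\dots\otimes h_N$ of smooth functions with disjoint supports. Then \eqref{poly} is clear, and $\|\CI G\|^2+\CE_0(\CI G)\le(1+N^2)\|G\|^2$. Moreover $\CI G$ vanishes on $M_K$. Composing it with smooth functions which vanish near $0$ and approximate the identity, we approximate it by elements of $\CC$. By \eqref{crude} such $G$ are dense in $L^2(\nu_N)$, and the claim follows.

Now let $F\in\CW$. Write $x=(x',x_N)$, $G=F_N-F_{N-1}$ and $q=N-1-p$. The function $F_N$ is symmetric and $F_{N-1}$ does not depend on $x_N$. So \eqref{poly} and Jensen's inequality give
\[
\CE_0(\CI F_N)\le N^2\|G\|^2\;.
\]
On the other hand,
\[
\|G\|^2=\int\Cov_{x'}\big(F,\,m(G(x',\cdot))\big)\,\nu_{N-1}(dx')\;.
\]
For bounded measurable $h$, the function $m(h)$ has weak gradient $h$. Thus $\Var_{x'}m(h)\le q^{-1}\E_{x'}m(h^2)$, and this extends to square-integrable $h$ by truncation. Applying Cauchy--Schwarz and then Lemma \ref{bl}(a) to both factors gives $\|G\|^2\le q^{-1}\CE_0(F)^{1/2}\|G\|$. Therefore
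\[
\CE_0(\CI F_N)\le\Big(\frac N{N-1-p}\Big)^2\CE_0(F)\;.
\]
By \eqref{sample}, $\CI F_N\to F$ in $L^2$. Being bounded in $\CW$, the sequence converges weakly there, so $F$ lies in the closure of $\CC$.
\end{proof}

\subsection{Construction of the global flow}

By Proposition \ref{core} and the Stone--Weierstrass theorem, $(\CE,\CW)$ is a regular strongly local Dirichlet form on $\CX$. It is therefore associated with a $\pi$-symmetric diffusion which is not killed inside $\CX$ (\cite{FOT11}, Theorems 7.2.1 and 4.5.3). Let $T_t$ be its semigroup and $\mathfrak t$ its lifetime.

By \eqref{ibp} the generator extends $(\CL,\CC)$. Apply this to $\chi\,m(h)$ and $\chi\,m(h)^2$, where $\chi\in\CC$ equals $1$ near a large compact set. We find that \eqref{flow} holds up to time $\mathfrak t$, from every admissible law.

\begin{proposition}
The lifetime is almost surely infinite.
\end{proposition}

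\begin{proof}
If $K=0$ then $\CX$ is compact and there is nothing to prove. So let $K\ge1$. Choose a smooth symmetric function $d_2$ on $M\times M$, equal to $d^2$ near the diagonal and positive off it. For large $R$ put
\[
k_R=-\tfrac12\log(d_2+e^{-2R})\;,\qquad Y=R^{-1}\iint k_R\,dm\,dm\;.
\]
Fix $N>2p$ and $\delta=1/(2N^2)$. If $Y\le\delta$, two samples from $m$ are within distance $e^{-R}$ with probability at most $2\delta$. So $N$ samples are $e^{-R}$-separated with probability at least $1/2$. Hence $\{Y\le\delta\}$ is compact in $\CX$. Also, by \eqref{crude} with $2p$ in place of $p$,
\begin{equation}\label{growth}
\E_\mu[V^{2p};\,Y\le\delta]\lesssim e^{CR}\;.
\end{equation}

Let $F=\chi(Y)$, where $\chi$ is smooth with values in $[0,1]$, equal to $1$ on $(-\infty,\delta/4]$ and to $0$ on $[\delta/2,\infty)$. Approximating $k_R$ in $C^\infty$ by sums of products shows that $F$ is in the domain of the generator, with
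\[
|\CL F|\lesssim(1+G/R)\,\mathbf 1_{Y\le\delta}\;,\qquad G=\sup_y|\langle\psi,k_R(\cdot,y)\rangle_E|\;.
\]
We have $|\nabla^jk_R|\lesssim(d+e^{-R})^{-j}$ for $j\ge1$. So the Gaussian field defining $G$ has variance $O(R)$, and its derivatives have variance $e^{O(R)}$. The Dudley and Borell inequalities give $\mu(G>AR)\le e^{-cA^2R}$ for all sufficiently large $A$. By \eqref{growth} and Cauchy--Schwarz, we can fix $A$ so that
\[
|\CL F|\le C_0+\mathcal R_R\;,\qquad\|\mathcal R_R\|_{L^1(\pi)}\to0\quad\text{as }R\to\infty\;,
\]
with $C_0$ independent of $R$. Then $T_t1\ge T_tF\ge F-C_0t-\int_0^tT_s\mathcal R_R\,ds$. As $R\to\infty$ we have $Y\to0$ for every nonatomic $m$. Hence $T_{t_0}1\ge1/2$ almost everywhere, where $t_0=1/(2C_0)$. The survival probability is excessive, hence finely continuous, so this bound holds quasi-everywhere.

Let $\mathfrak t_j\uparrow\mathfrak t$ be the exit times from a compact exhaustion of $\CX$. There is no killing inside $\CX$, so $\mathfrak t_j<\mathfrak t$ when $\mathfrak t<\infty$. By the strong Markov property,
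\[
\tfrac12\PP(\mathfrak t\le T)\le\PP(\mathfrak t_j\le T,\ \mathfrak t>\mathfrak t_j+t_0)\;.
\]
The right-hand side tends to $0$ as $j\to\infty$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{wellposed}]
Only uniqueness remains. Let $\mathbf P$ be a stationary solution and let $0\le s<t\le T$. For a finite sum $X=\sum G_ih_i$, with $G_i\in\CC$ and $h_i$ smooth, put
\[
\Div X=\sum_i(\partial_{h_i}G_i+G_ib_{h_i})\;,\qquad|X|^2=\int\Var_m(X)\,d\pi\;.
\]
Sum the expression
\[
G(m_r)\big(m_{r'}(h)-m_r(h)\big)+G(m_{r'})\big(m_r(h)-m_{r'}(h)\big)
\]
over consecutive points $r<r'$ of a fine partition of $[s,t]$. The result converges to minus the covariation, that is to $-2\int_s^t\partial_hG\,dr$. The two terms also converge separately, to a forward and a backward It\^o integral. Each of these is $\int_s^tGb_h\,dr$ plus a martingale increment. The It\^o isometry in both directions now gives
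\begin{equation}\label{ito}
\Big\|\int_s^t\Div X(m_r)\,dr\Big\|_{L^2(\mathbf P)}\le\sqrt{2T}\,|X|\;.
\end{equation}

Let $Z$ be a bounded integrable function of $(m_r)_{r\le s}$. Let $u_r$ be the $\pi$-density of $m_r$ under $Z\mathbf P$, which is bounded in $L^2(\pi)$ uniformly in $r$. Put $v=\int_s^tu_r\,dr$. By \eqref{ito} and the Riesz theorem there is $Dv$, of finite energy, with
\[
\int v\,\partial_hG\,d\pi=-\int G\,v_h\,d\pi\quad(G\in\CC)\;,\qquad v_h=vb_h+\Cov_m(Dv,h)\;.
\]

We check that $Dv$ is a weak gradient. Applying the last identity to $G\circ\tau^h_a$ and integrating gives
\[
\int(G\circ\tau^h_\eps-G)\,v\,d\pi=-\int_0^\eps\!\!\int(G\circ\tau^h_a)\,v_h\,d\pi\,da\;.
\]
This is an identity between Radon measures, so it holds for all bounded Borel $G$ of compact support. Take $h=\gamma e_j$ with $j\le J$, and $G=\chi(\xi_1,\dots,\xi_J)\mathbf 1_A$ with $\chi\in C_c^\infty(\R^J)$. Here $A$ is a set of values of $(\xi_i)_{i>J}$ for which $m$ stays in a fixed compact subset of $\CX$ on the support of $\chi$. Such sets exhaust almost all values, since $m$ has no atoms. Now differentiate at $\eps=0$. As $b_h$ is the logarithmic derivative in $\xi_j$ of the density of $\pi$ on a slice, we obtain $\partial_{\xi_j}v=\gamma\Cov_m(Dv,e_j)$ weakly. Thus $v\in\CW$.

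For $G\in\CC$, the forward equation gives
\[
\int(u_t-u_s)G\,d\pi=\int v\,\CL G\,d\pi=-\CE(v,G)\;.
\]
By Proposition \ref{core}, the outer terms agree for all $G\in\CW$. So $\int(u_t-u_s)G\,d\pi=\int_s^t\!\int u_r\CL G\,d\pi\,dr$ for every $G$ in the domain of the self-adjoint generator. By the spectral theorem $u_t=T_{t-s}u_s$. Since $Z$ was arbitrary, $\mathbf P$ is Markov with semigroup $T_t$.
\end{proof}

\section{Liouville measures with insertions}\label{insertions}

In this section $\theta$ is an insertion and $\bar m=\E_\theta m$ is the mean measure. Constants depend on $\theta$ only through its mass.

\subsection{A coupling with the Gaussian field}

\begin{lemma}\label{coupling}
On an extension of $\PP_\theta$ there is a random $\hat m\in\CP$ with mean $\bar m$ such that $\tilde\psi=\psi'+q\gamma k\hat m$ has law $\mu$, and
\[
\omega=\exp\big(\gamma^2k\theta-q\gamma^2k\hat m\big)\,\omega(\tilde\psi)\;.
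\]
\end{lemma}

\begin{proof}
Given the later coordinates, the law of the first $J$ coordinates of $\psi'$ is invariant for
\[
d\xi_j=-\xi_j\,dt-q\gamma\,m(e_j)\,dt+\sqrt2\,dB^j\;.
\]
Run this equation in stationarity on $(-\infty,0]$, and let $\hat m$ be the average of $m$ against $e^t\,dt$. Then $\E\hat m=\bar m$, and
\[
\xi_j(0)+q\gamma\hat m(e_j)=\sqrt2\int_{-\infty}^0e^t\,dB^j_t\;,\qquad j\le J\;,
\]
are independent standard Gaussians. The law of $\psi'$ at time $0$ does not depend on $J$, and $\CP$ is compact. Any subsequential limit in law of $(\psi',\hat m)$ as $J\to\infty$ has the first two properties.

For the last one, let $\omega^\eps$ be the approximation of the chaos built from the averages $\psi_{B(y,\eps)}$. Then
\[
\omega^\eps(\psi')(dy)=\exp\big(-q\gamma^2\hat m(k\upsilon_{B(y,\eps)})\big)\,\omega^\eps(\tilde\psi)(dy)\;.
\]
Both approximations converge in probability (\cite{Sha16}, Theorem 25). If $k$ is replaced in the exponent by the continuous kernel $k\wedge a$, we can pass to the limit on the right. For $\eps<e^{-a}$, the replacement changes the right-hand side in total variation by at most
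\[
C\sup_w\int\log_+\big(Ce^{-a}/d(y,w)\big)\,\omega^\eps(\tilde\psi)(dy)\;.
\]
By Kahane's convexity inequality, the upper bounds in Lemma \ref{gmc}(a),(b) with $B=M$ hold for $\omega^\eps$ uniformly in $\eps$. So this error tends to $0$ in probability as $a\to\infty$, uniformly in $\eps$.
\end{proof}

From now on $\tilde\omega_B$ and $\Lambda_B$ denote the objects of Lemma \ref{gmc} for the field $\tilde\psi$, while $\zeta_B$ still refers to $\psi$. Put $U^\theta_r(y)=\int\log_+(r/d(y,w))\,\theta(dw)$.

\begin{lemma}\label{local}
For every ball $B$ of radius $r$,
\[
\omega|_B\lesssim\zeta_B\,e^{\gamma^2U_r^\theta}\,\tilde\omega_B\;,\qquad V\ge\omega(B)\gtrsim\Lambda_B^{-C}\zeta_B\;.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{coupling} and \eqref{kernel}, $\omega|_B\asymp\zeta_B\exp(\gamma^2U^\theta_r-q\gamma^2U_r^{\hat m})\,\tilde\omega_B$. This gives the upper bound. By Lemma \ref{gmc}(b), the average of $U^{\hat m}_r$ under the normalization of $\tilde\omega_B$ is at most
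\[
\int_0^\infty\min(1,\Lambda_B^2e^{-\iota t})\,dt=(1+2\log\Lambda_B)/\iota\;.
\]
Jensen's inequality gives the lower bound.
\end{proof}

\subsection{Necks carry little mass}

Fix $z\in M$, and write $B_\ell=B(z,e^{-\ell})$ and $\zeta_\ell=\zeta_{B_\ell}$ for $\ell\ge0$. By Lemma \ref{coupling}, $\E_\theta\log\zeta_\ell=H(\ell)+O(1)$, where
\[
H(\ell)=-\alpha\ell+\gamma^2\int\min\Big(\ell,\log\frac1{d(z,w)}\Big)(\theta-q\bar m)(dw)\;.
\]
The left derivative of this profile is bounded, and is given by
\begin{equation}\label{slope}
H'(\ell)=-\alpha+\gamma^2\theta(B_\ell)-q\gamma^2\bar m(B_\ell)\;.
\end{equation}
Since $\Var_\mu(\psi_{B_\ell}-\psi_{B_{\ell'}})=|\ell-\ell'|+O(1)$, Lemma \ref{bl}(b) gives
\begin{equation}\label{ratio}
\E_\theta(\zeta_\ell/\zeta_{\ell'})^s\lesssim\exp\Big(s\big(H(\ell)-H(\ell')\big)+\tfrac{\gamma^2s^2}2|\ell-\ell'|\Big)\;.
\end{equation}

Suppose that $A\subset B_\ell$ and that $U^\theta_{e^{-\ell}}\le C_0$ on $A$. Lemma \ref{local} gives $m(A)\lesssim\Lambda_{B_\ell}\Lambda_{B_{\ell'}}^C\zeta_\ell/\zeta_{\ell'}$. We use $m(A)\le m(A)^s$ for a small $s>0$, then H\"older's inequality and \eqref{ratio}. The result is that, for $\eta>0$,
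\begin{equation}\label{decay}
H(\ell)\le H(\ell')-\eta|\ell-\ell'|+C_0\quad\Longrightarrow\quad\bar m(A)\le Ce^{-c|\ell-\ell'|}\;,
\end{equation}
where $c,C$ depend on $\eta$ and $C_0$.

\begin{lemma}\label{neck}
Let $q>0$. For every $\eps>0$ there is $R$ with the following property. If $0\le a<b\le\infty$ and $\theta$ does not charge $\{e^{-b}<d(z,\cdot)<e^{-a}\}$, then $\bar m(B_{a+R}\setminus B_{b-R})\le\eps$.
\end{lemma}

\begin{proof}
Take $R\ge3$ and cover the region by the annuli $A_\ell=B_\ell\setminus B_{\ell+1}$, for $\ell=a+R,a+R+1,\dots$ with $\ell<b-R$. On $A_\ell$ the function $U^\theta_{e^{-\ell}}$ is bounded. By \eqref{slope}, $H$ is convex on $(a,b)$, and
\[
q\gamma^2\bar m(A_\ell)=H'(\ell+1)-H'(\ell)\;.
\]
Put $\eta=q\gamma^2\eps/4$. The annuli with $-\eta\le H'(\ell)\le H'(\ell+1)\le\eta$ have total mass at most $\eps/2$.

If $H'(\ell)<-\eta$, then $H(\ell)\le H(a)-\eta(\ell-a)$. If $H'(\ell+1)>\eta$, then $b<\infty$, since otherwise $H'\le\gamma^2-\alpha<0$ on $(a,\infty)$. In that case $H(\ell)\le H(b)-\eta(b-\ell)+C$. By \eqref{decay}, these two kinds of annuli have total mass $O(e^{-cR})$.
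\end{proof}

For the rest of the paper we fix an integer $N>\max(p,p_c)$.

\begin{proposition}\label{doeblin}
There are $\delta_0,c>0$ such that the set
\[
S=\{y\in M^N:\ \min_{i\ne j}d(y_i,y_j)\ge\delta_0\diam y>0\}
\]
satisfies $\E_x\,m^{\otimes N}(S)\ge c$ for every configuration $x$ of $N$ distinct points.
\end{proposition}

\begin{proof}
For each $i$, the numbers $-\log d(x_i,x_j)$, $j\ne i$, cut $[0,\infty)$ into at most $N$ intervals. Apply Lemma \ref{neck} to each of them, with $z=x_i$ and $\eps=1/(2N^2)$. Removing the resulting regions leaves $\bar m$-mass at least $1/2$.

If $y$ is a remaining point and $x_i$ is nearest to it, then $-\log d(y,x_i)$ is within $R$ of a finite endpoint of one of the intervals for $i$. So, up to the null set $\{x_1,\dots,x_N\}$, the remainder is covered by a bounded number of sets of the form
\[
A=\{y\in B:\ \min_jd(y,x_j)\ge r/e\}\;,\qquad B=B(x_i,r)\;.
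\]
One of them has $\bar m(A)\ge c_1$, where $c_1>0$ does not depend on $x$. On $A$ we have $U^\theta_r\le N$, so $m|_A\lesssim\Lambda_B^C\tilde\omega_B$ by Lemma \ref{local}.

With probability at least $c_1/4$, we have both $m(A)\ge c_1/2$ and $\Lambda_B\le C$. Then $m(A\cap B')\lesssim(r'/r)^\iota$ for all balls $B'$ of radius $r'$. On this event, $N$ samples lie in $A$ at mutual distance at least $2\delta_0r$ with probability at least $(c_1/2)^N-C\delta_0^\iota$. Choose $\delta_0$ small.
\end{proof}

\subsection{The weight of a bubble}

For $s\ge p$ with $s>s_*$, define
\[
w_s(B)=\E_\mu[\zeta_B^sV^{p-s}]\;,\qquad w=w_N\;.
\]
By the Cameron--Martin formula, $\zeta_B^sV^{p-s}\mu/w_s(B)$ is the law $\PP_\theta$ with $\theta=s\upsilon_B$.

\begin{proposition}\label{weights}
Let $B=B(z,r)$.
\begin{enumerate}
\item[(a)] For each such $s$, $w_s(B)\asymp w(B)$.
\item[(b)] Fix $\delta>0$ and $N'\ge N$. If $x\in B^{N'}$ has mutual distances at least $\delta r$, then $Z_{N'}(x)\asymp r^{-nN'}w(B)$.
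\item[(c)] If $p<p_c$, then $w(B_{\ell+j})\lesssim e^{-(n+c)j}w(B_\ell)$ for some $c>0$ and all $\ell,j\ge0$. If $p\ge p_c$, then $w(B)\asymp r^{\beta(p)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We may assume $B=B_L$ with $L\ge0$. Let $\theta=s\upsilon_B$. We claim that $\bar m(B_{(L-R)_+})\ge c$ for some constants $R$ and $c>0$. This is trivial for bounded $L$. On $(0,L)$ we have
\[
H'(\ell)=\gamma^2(s-s_*)-q\gamma^2\bar m(B_\ell)\;.
\]
If $q>0$, apply Lemma \ref{neck} to $(0,L)$ with $\eps=(s-s_*)/(4q)$. Either $\bar m(B_{L-R})\ge\eps$, which is the claim, or $\bar m(B_R)\le2\eps$. In the second case, and also when $q=0$, we have $H'\ge\gamma^2(s-s_*)/2$ on $(R,L)$. Then \eqref{decay} with $\ell'=L$, summed over annuli, gives $\bar m(M\setminus B_{L-R'})\le1/2$ for a large constant $R'$. This proves the claim.

Put $B'=B_{(L-R)_+}$. With probability bounded below we have $V\lesssim\omega(B')$. Lemma \ref{local} gives $\omega(B')\lesssim\Lambda_{B'}\zeta_{B'}$ and $V\gtrsim\Lambda_B^{-C}\zeta_B$. The ratio $\zeta_{B'}/\zeta_B$ has bounded mean by \eqref{ratio}. Hence $V\asymp\zeta_B$ with probability bounded below. For any other allowed exponent $s'$,
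\[
w_{s'}(B)/w_s(B)=\E_\theta(\zeta_B/V)^{s'-s}\gtrsim1\;.
\]
Exchanging $s$ and $s'$ proves (a).

(b) Let $\theta=N'\upsilon_B$ and $G=\exp(\gamma^2k(\sum\delta_{x_i}-\theta))$. From the definitions,
\[
\frac{Z_{N'}(x)}{w_{N'}(B)}=\frac{e^{\gamma^2\sum_{i<j}k(x_i,x_j)}}{r^{\alpha N'}e^{\gamma^2N'^2\Var_\mu(\psi_B)/2}}\,\E_\theta\,m(G)^{-q}\asymp r^{-nN'}\,\E_\theta\,m(G)^{-q}\;.
\]
By \eqref{kernel} and the separation of the points, $1\lesssim G\lesssim1+\mathbf 1_{B'}\sum_i(r/d(x_i,\cdot))^{\gamma^2}$, where now $B'=B(z,2r)$. Lemma \ref{local} gives $m|_{B'}\lesssim\Lambda_{B'}^C\tilde\omega_{B'}$. So by \eqref{singular}, $m(G)\lesssim1$ with probability at least $1/2$. Thus $\E_\theta m(G)^{-q}\asymp1$, and (a) applies.

(c) If $p<p_c$, choose $s\in(\max(p,s_*),p_c)$, so that $\beta(s)>n$. Let $\theta=s\upsilon_{B_\ell}$. Since $\theta(B_{\ell+t})\lesssim e^{-nt}$, \eqref{slope} gives $H(\ell+j)-H(\ell)\le-\alpha j+C$. By \eqref{ratio},
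\[
w_s(B_{\ell+j})/w_s(B_\ell)=\E_\theta(\zeta_{\ell+j}/\zeta_\ell)^s\lesssim e^{-\beta(s)j}\;.
\]
If $p\ge p_c$, we may take $s=p$ in (a), and $w_p(B)=\E_\mu\zeta_B^p\asymp r^{\beta(p)}$.
\end{proof}

\section{Long-time behavior}\label{longtime}

\subsection{Reduction to the scale}

For an integer $\ell\ge0$ and $z\in M$, let $S_\ell(z)$ be the set of $x\in B(z,e^{-\ell})^N$ with mutual distances at least $\delta_1e^{-\ell}$. We fix $\delta_1\le\delta_0/(2e)$ so small that $S_\ell(z)$ fills at least half of the volume of $B(z,e^{-\ell})^N$. Write $[G]_{\ell,z}$ for the volume average of $G$ over $S_\ell(z)$, and put
\[
W_\ell(z)=e^{n\ell}\,w(B(z,e^{-\ell}))\;.
\]

A given configuration belongs to $S_\ell(z)$ for boundedly many $\ell$, and for a set of $z$ of volume $O(e^{-n\ell})$. Conversely, let $x\in S$ and $\ell=\max(0,\lfloor-\log(2\diam x)\rfloor)$. Then $x\in S_\ell(z)$ for all $z\in B(x_1,e^{-\ell}/2)$. So by Proposition \ref{weights}(b), every measurable $G$ on $M^N$ satisfies
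\begin{equation}\label{blocks}
\int_SG^2\,d\nu_N\lesssim\sum_\ell\int W_\ell(z)\,[G^2]_{\ell,z}\,dz\lesssim\|G\|^2\;.
\end{equation}

Put $\CD(G)=\int(G(x)-G(y))^2\,\nu_{2N}(dx,dy)$. By Proposition \ref{doeblin},
\begin{equation}\label{reduce}
\|G\|^2\lesssim\int G(x)^2\mathbf 1_S(y)\,\nu_{2N}(dx,dy)\lesssim\CD(G)+\int_SG^2\,d\nu_N\;.
\end{equation}
Now fix $F\in\CW$ and put $a_\ell(z)=[F_N]_{\ell,z}$. By \eqref{sample}, $\CD(F_N)\le4\|F-F_N\|^2\lesssim\CE(F)$.

\begin{lemma}\label{neighbors}
There are functions $\Delta_\ell\ge0$ with $\sum_\ell\int W_\ell\Delta_\ell\,dz\lesssim\CE(F)$ and the following property. Let $d(z,z')\le e^{-\ell}$ and $-1\le\ell'-\ell\le\log(1/\delta_1)$. Then the average of $(F_N(x)-F_N(x'))^2$ over $S_\ell(z)\times S_{\ell'}(z')$ is at most $\Delta_\ell(z)$.
\end{lemma}

\begin{proof}
Both sets lie in $B^N$, where $B=B(z,4e^{-\ell})$. By Proposition \ref{weights}(b), $w(B)\asymp w(B(z,e^{-\ell}))$. Fix a small $\delta_2>0$. Given $x$ and $x'$, at least half of the $y\in B^N$ make both $(x,y)$ and $(x',y)$ $\delta_2e^{-\ell}$-separated. Average the inequality
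\[
(F_N(x)-F_N(x'))^2\le2(F_N(x)-F_N(y))^2+2(F_N(x')-F_N(y))^2
\]
over these $y$, and then over $x,x'$. By Proposition \ref{weights}(b) with $N'=2N$, the result is at most $\Delta_\ell(z)\coloneqq C\,\CD_{\ell,z}/w(B)$. Here $\CD_{\ell,z}$ is the contribution to $\CD(F_N)$ of the $\delta_2e^{-\ell}$-separated configurations in $B^{2N}$. Finally, $\sum_\ell\int e^{n\ell}\CD_{\ell,z}\,dz\lesssim\CD(F_N)$ by the overlap count used for \eqref{blocks}.
\end{proof}

Combining \eqref{sample}, \eqref{blocks}, \eqref{reduce} and Lemma \ref{neighbors}, we obtain
\begin{equation}\label{chain}
\|F\|^2\lesssim\CE(F)+\sum_\ell\int W_\ell\,a_\ell^2\,dz\;,\qquad\sum_\ell\int W_\ell\,(a_{\ell+1}-a_\ell)^2\,dz\lesssim\CE(F)\;.
\end{equation}

\subsection{Below and above the threshold}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Lemma \ref{radon}, $\pi$ is finite, so the constants belong to $\CW$. Since $B(z,1)=M$, the number $a_0$ does not depend on $z$. Subtract it from $F$. By Proposition \ref{weights}(c),
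\[
W_\ell^{1/2}|a_\ell|\lesssim\sum_{j<\ell}e^{-c(\ell-j)}\,W_j^{1/2}|a_{j+1}-a_j|\;.
\]
Young's convolution inequality and \eqref{chain} give $\|F\|^2\lesssim\CE(F)$. This is the Poincar\'e inequality. It gives exponential convergence for $L^2$ densities, and these are dense in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Now $W_\ell\asymp e^{(n-\beta(p))\ell}$ grows exponentially. By \eqref{blocks}, $\sum_\ell\int W_\ell a_\ell^2\,dz<\infty$, so $a_\ell(z)\to0$ for almost every $z$. Hence
\[
W_\ell^{1/2}|a_\ell|\lesssim\sum_{j\ge\ell}e^{-c(j-\ell)}\,W_j^{1/2}|a_{j+1}-a_j|\;.
\]
As before $\|F\|^2\lesssim\CE(F)$, this time for every $F\in\CW$. So $T_t$ has norm at most $e^{-c_0t}$ on $L^2(\pi)$, for some $c_0>0$.

Let $\Theta(m)=\int\min_{i\ne j}d(x_i,x_j)\,m^{\otimes(K+1)}(dx)$. This function has a bounded weak gradient. It is Lipschitz on $\CP$ and vanishes on $M_K$. Using also the cells in the proof of Lemma \ref{radon}, we get
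\[
\dist(m,M_K)^C\lesssim\Theta(m)\lesssim\dist(m,M_K)\;.
\]
By Lemma \ref{radon}, a cutoff of $\Theta/\eps$ shows that $O_\eps=\{\Theta>\eps\}$ has capacity $O(\eps^{-C})$. The probability of hitting $O_\eps$ within unit time is at most $e$ times its equilibrium potential, whose squared $L^2$ norm is at most the capacity (\cite{FOT11}, Section 4.2). For an initial density $u_0\in L^2(\pi)$, it follows that
\[
\PP\big(m_t\in O_\eps\text{ for some }t\in[j,j+1]\big)\lesssim e^{-c_0j}\eps^{-C}\|u_0\|\;.
\]
Take $\eps=e^{-cj}$ with $c$ small, and apply the Borel--Cantelli lemma. Choosing $u_0>0$ gives the conclusion for almost every starting point, and hence for every admissible law.
\end{proof}

\subsection{The critical case}

Here $p=p_c$, so that $\beta(p)=n$ and $W_\ell\asymp1$. We first show that conditioning on just two points already gives a finite measure, and we identify its small-scale limit.

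\begin{lemma}\label{two}
Let $x=(x_1,x_2)$ and $r=d(x_1,x_2)>0$. Then
\begin{equation}\label{twobound}
Z_2(x)\lesssim r^{-n}\;,\qquad Z_2(x)\,\E_x\,m(B(x_1,e^{-j}r))\lesssim r^{-n}e^{-cj}\quad(j\ge0)\;.
\end{equation}
As $r\to0$, the law under $\PP_x$ of $m$ in the blow-up coordinates at $x$ converges to the unit volume quantum sphere, uniformly in $x$.
\end{lemma}

\begin{proof}
Let $B=B(x_1,r)$ and $\theta^*=\delta_{x_1}+\delta_{x_2}+(p-2)\upsilon_B$. Let $\E^*$ refer to
\[
\psi=\psi'+\gamma k\theta^*\;,\qquad\omega=e^{\gamma^2k\theta^*}\omega(\psi')\;,\qquad\psi'\sim\mu\;,
\]
with no weight. Objects built from $\psi'$ carry a prime. Write $V^{p-2}=\zeta_B^{p-2}(V/\zeta_B)^{p-2}$ and absorb the first factor by the Cameron--Martin formula. For every $\Phi\ge0$ this gives
\begin{equation}\label{star}
Z_2(x)\,\E_x\Phi(m)=c(x)\,\E^*\big[(V/\zeta_B)^{p-2}\Phi(m)\big]\;,
\end{equation}
where
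\[
c(x)\asymp r^{-\gamma^2+(\alpha-2\gamma^2)(p-2)-\gamma^2(p-2)^2/2}=r^{\beta(p)-2n}=r^{-n}\;.
\]

Fix $s\in(0,p_c-1)$, and let $B^j=B(x_1,e^jr)$. On the annulus $A^j=B^j\setminus B^{j-1}$ with $j\ge2$, we have $k\theta^*-\upsilon_B(k\theta^*)=-pj+O(1)$. Therefore
\[
\omega(A^j)/\zeta_B\lesssim e^{-\gamma^2pj}\,(\zeta'_{B^j}/\zeta'_B)\,\omega'_{B^j}(A^j)\;.
\]
Weighting by $(\zeta'_{B^j}/\zeta'_B)^s$ shifts $\psi'-\psi'_{B^j}$ by $O(1)$ on $A^j$. So by Lemma \ref{gmc}(a),
\[
\E^*(\omega(A^j)/\zeta_B)^s\lesssim e^{(\alpha s-\gamma^2ps+\gamma^2s^2/2)j}=e^{-\gamma^2s(p_c-1-s)j/2}\;.
\]
On $B^1$ we argue in the same way, using \eqref{kernel} and \eqref{singular}. We find that $V/\zeta_B$ has a bounded $s$-th moment, and that
\begin{equation}\label{tails}
\E^*\Big(\zeta_B^{-1}\,\omega\big(\{d(x_1,\cdot)>e^jr\}\cup\{\min_id(x_i,\cdot)\le e^{-j}r\}\big)\Big)^s\lesssim e^{-cj}\;.
\end{equation}
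Also $V/\zeta_B\gtrsim\omega'_B(B)$, so all its negative moments are bounded. Since $p-2<p_c-1$, the weight $(V/\zeta_B)^{p-2}$ is bounded in $L^{1+\eps}$ for some $\eps>0$. Now \eqref{twobound} follows from \eqref{star}, \eqref{tails} and H\"older's inequality.

Finally let $r\to0$ and use the blow-up coordinates. Since $k+\log d$ is continuous, the difference between the covariances of $\psi'-\psi'_B$ and $\Psi$ tends to $0$ locally uniformly. For the same reason, $k\upsilon_B=-l+\text{const}+o(1)$. The measure $\omega/\zeta_B$ is a constant times $\exp(\gamma^2k\theta^*-\gamma^2k\upsilon_B)$ times the Wick-ordered chaos of $\psi'-\psi'_B$. Up to a deterministic factor of order one, this density converges to the one in \eqref{sphere}, locally uniformly on $\R^n\setminus\{0,\mathbf e\}$.

Kahane's inequality, applied in both directions to Laplace functionals, gives convergence in law of $\omega/\zeta_B$ to $\omega_\infty$ on that set, up to the same factor. By \eqref{tails}, the convergence holds for finite measures on $\R^n$. The weights in \eqref{star} are uniformly integrable, and the factor cancels on normalizing.
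\end{proof}

Let $L(x_1,x_2)=\lfloor-\log d(x_1,x_2)\rfloor$. By \eqref{twobound}, for $\ell,j\ge0$,
\begin{equation}\label{scales}
\begin{gathered}
\nu_2\big(x_1\in dz,\ L(x_1,x_2)=\ell\big)\lesssim dz\;,\\
\nu_3\big(x_1\in dz,\ L(x_1,x_2)=\ell,\ L(x_1,x_3)=\ell+j\big)\lesssim e^{-cj}\,dz\;.
\end{gathered}
\end{equation}

\begin{lemma}\label{twopoincare}
For $F\in\CW$, the function $a(x_1,x_2)=a_{L(x_1,x_2)}(x_1)$ satisfies $\|F-a\|^2\lesssim\CE(F)$.
\end{lemma}

\begin{proof}
By \eqref{sample} it suffices to bound $G=F_N-a$, for which we use \eqref{reduce}. If $x\in S_\ell(z)$, then Lemma \ref{neighbors} applies with $z'=x_1$ and $\ell'=L(x_1,x_2)$. So $[G^2]_{\ell,z}\le4\Delta_\ell(z)$, and \eqref{blocks} gives $\int_SG^2\,d\nu_N\lesssim\CE(F)$.

It remains to bound $\CD(a)$. We pass from $(x_1,x_2)$ to $(y_1,y_2)$ through $(x_1,y_1)$ and $(y_1,x_1)$. By \eqref{scales}, the two kinds of steps cost
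\begin{align*}
\int(a(x_1,x_2)-a(x_1,x_3))^2\,d\nu_3&\lesssim\sum_{\ell,j}e^{-cj}\int(a_{\ell+j}-a_\ell)^2\,dz\;,\\
\int(a(x_1,x_2)-a(x_2,x_1))^2\,d\nu_2&\lesssim\sum_\ell\int\Delta_\ell\,dz\;.
\end{align*}
Both are $O(\CE(F))$, by \eqref{chain} and Lemma \ref{neighbors}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Taking $G=1$ in \eqref{blocks} shows that $\pi$ is infinite.

\emph{Recurrence.} Let $\chi_R=(1-L/R)_+$ and $\Phi_R=\iint\chi_R\,dm\,dm$. By \eqref{scales}, $\Phi_R\in\CW$, and
\begin{equation}\label{cutoff}
\CE_0(\Phi_R)\le2\int(\chi_R(x_1,x_2)-\chi_R(x_1,x_3))^2\,d\nu_3\lesssim R^{-2}\sum_{\ell<R}\sum_jj^2e^{-cj}\lesssim R^{-1}\;.
\end{equation}
Since $\Phi_R\uparrow1$ almost everywhere, the form is recurrent (\cite{FOT11}, Theorem 1.6.3).

If $A$ is an invariant set, then $\mathbf 1_A\Phi_R\in\CW$. For large $R$ the function $\Phi_R$ is smooth and positive on slices, so $\mathbf 1_A$ is constant on almost every slice. By Kolmogorov's zero-one law $A$ is trivial. An irreducible recurrent process visits each set of positive capacity at arbitrarily large times (\cite{FOT11}, Theorem 4.7.1). As $\pi$ has full support, this applies to all nonempty open sets.

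\emph{Concentration.} By approximation in total variation, we may assume that the initial density $u_0$ is in $L^2(\pi)$. Put $u_t=T_tu_0$. A function of zero energy is constant, and hence zero. So the spectral theorem gives
\[
\|u_t\|\to0\;,\qquad t\,\CE(u_t)\to0\;,\qquad\int_0^\infty\CE(u_s)\,ds<\infty\;.
\]
Sample $x_1,x_2$ from $m_t$. For fixed $R$, \eqref{scales} gives $\PP(L<R)\lesssim R^{1/2}\|u_t\|\to0$. So $d(x_1,x_2)\to0$ in probability, and therefore $\dist(m_t,M_1)\to0$ in probability.

\emph{The bubble.} Choose $R=R(t)$ with $R/t\to\infty$ and $R\,\CE(u_t)\to0$. By \eqref{cutoff} and Cauchy--Schwarz,
\[
\PP(L\ge R)\le1-\int u_t\Phi_R\,d\pi=1-\int u_0\Phi_R\,d\pi+\int_0^t\CE(u_s,\Phi_R)\,ds\le o(1)+C\sqrt{t/R}\;,
\]
which tends to $0$. The law of $(m_t,x_1,x_2)$ is $u_t(m)\,m(f)^p\,\nu_2(dx)\,\PP_x(dm)$. Let $a^t\ge0$ be the function which Lemma \ref{twopoincare} associates with $u_t$. Since $\nu_2(L<R)\lesssim R$, this law differs in total variation from
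\[
a^t(x)\,\mathbf 1_{L(x)<R}\,m(f)^p\,\nu_2(dx)\,\PP_x(dm)
\]
by at most $\PP(L\ge R)+C(R\,\CE(u_t))^{1/2}$, which also tends to $0$.

Under the latter measure, the conditional law of $m$ given $x$ is proportional to $m(f)^p\,\PP_x$, and $d(x_1,x_2)\to0$ in probability. By Lemma \ref{two}, as $d(x_1,x_2)\to0$ we have $m(f)-f(x_1)\to0$ in $\PP_x$-probability, and the blow-up converges to the quantum sphere. This completes the proof.
\end{proof}

\section{Applications and discussion}\label{discussion}

\subsection{The flows NQF and LQF}

In the coordinates $(m,V)$, the Dirichlet form for NQF in \cite{Pia25} is a skew product of $\CE$ with a one-dimensional form in $V$. The same is true of LQF with a constant prescribing function. So in the setting of that paper, our diffusion is the normalization of the process constructed there. Theorem \ref{main}(i) then says that NQF has a limiting shape in law as it shrinks to zero volume, when it is observed in the volume clock.

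\subsection{Examples}

On the round sphere $S^n$ with $\rho=1$ we have $\kappa=1$. For every positive $f$, the flow forms a bubble whose limit is the quantum sphere. This is the stochastic counterpart of the round bubbles of \cite{MS06}. With the conformal value $\rho=1+\gamma^2/2n$ we have $1<\kappa<2$, and $m_t$ is eventually exponentially close to the set of Dirac masses.

Next let $M$ be a product of hyperbolic surfaces of genera $g_1,g_2$, whose first Laplace eigenvalues exceed $2/3$. Then $P=-\Delta(-\Delta-2/3)$ satisfies (A1), $Q=2/3$, and
\[
\kappa=\tfrac23\rho\,(g_1-1)(g_2-1)\;.
\]
Take $\rho=1$, $f=1$ and two copies of the Klein quartic, which has genus $3$ and first eigenvalue above $2$ (\cite{FBP}). Then $P>4Q$ on functions of mean zero, so the product metric is a linearly stable fixed point of the deterministic flow. But $\kappa=8/3$. However weak the noise is, the stochastic flow almost surely concentrates on at most two points.

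\subsection{Remaining questions}

As in \cite{DS22,Pia25}, our initial conditions are of GMC type, and we do not treat smooth initial metrics. Our uniqueness class requires the equation in both directions of time. For $\kappa>1$ we only bound the number of concentration points. We expect that a single point survives and that its position converges, but we have not proved this.

\appendix

\section{GMC estimates and inversion}\label{appendix}

We prove Lemma \ref{gmc}. Parts (a)--(c) use standard arguments. Part (d) is a variant of the inversion theorems in \cite{BSS23,Vih24,Pia25}, and the proof below does not need local conformal flatness.

\emph{Part (a).} The field $\psi-\psi_B$ has covariance $\log(r/d)+O(1)$ on $B$. The measure $\omega_B$ is its Wick-ordered chaos over a measure comparable to $\upsilon_B$. Kahane's convexity inequality (\cite{Kah85}) says that a larger covariance increases the mean of a convex function of the mass. After rescaling, it lets us compare with one fixed log-correlated field. For that field all moments of order $s<p_c$ are finite (\cite{BP}, Chapter 3). Hence $\E\,\omega_B(B)^s\lesssim1$ for each $s<p_c$.

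If $B'$ meets $B$, then $\omega_B(B')\le(\zeta_{B'}/\zeta_B)\,\omega_{B'}(B')$, and $\E(\zeta_{B'}/\zeta_B)^s\asymp(r'/r)^{\beta(s)}$. Weighting by $(\zeta_{B'}/\zeta_B)^s$ shifts $\psi-\psi_{B'}$ by $O(1)$ on $B'$. The bound follows.

\emph{Part (b).} Choose $s\in(1,p_c)$ and $\iota>0$ with $\beta(s)>n+s\iota$. For each $j\ge0$, cover $B$ by $O(e^{nj})$ balls $B'$ of radius $e^{-j}r$. By (a), the sum of $(e^{\iota j}\omega_B(B'))^s$ over all $j$ and all these balls has bounded mean. Together with the negative moment, this gives $\Lambda_B$.

\emph{Part (c).} We may enlarge the $A_i$ slightly to open sets. By Fatou's lemma, it suffices to prove the bound uniformly for ball-average approximations of $\psi$. The covariance of $\gamma\psi$ between different $A_i$ is at most $v=\gamma^2\log(1/\eps)+C$.

Consider two fields on $\bigcup A_i$. The first is $\gamma\psi$, plus independent $\mathcal N(0,v)$ constants on the different $A_i$. The second consists of independent copies of $\gamma\psi$ on the $A_i$, plus one common $\mathcal N(0,v)$ constant. Their covariances agree within each $A_i$, and the second has the larger covariance between different sets. The product of the $s$-th powers of the masses has nonnegative mixed derivatives between different sets. Gaussian interpolation (\cite{Kah86}) therefore gives
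\[
\E\prod_i\omega(A_i)^s\le e^{Cv}\prod_i\E\,\omega(A_i)^s\lesssim\eps^{-C}\;.
\]

\emph{Part (d).} Let $h$ be smooth with mean zero, and write $B_z=B(z,r)$. Put
\[
Y_r=\int h(z)\log\omega_{B_z}(B_z)\,dz=\int h(z)\log m(B_z)\,dz-\gamma\int h(z)\,\psi_{B_z}\,dz\;.
\]
Let $\eta_z=m|_{B_z}/m(B_z)-\upsilon_{B_z}$, a signed measure of mass zero on $B_z$. Then $\partial_{\xi_j}Y_r=\gamma\int h(z)\eta_z(e_j)\,dz$. By the Gaussian Poincar\'e inequality,
\[
\Var_\mu Y_r\le\gamma^2\iint h(z)h(z')\,\E\,\eta_z(k\eta_{z'})\,dz\,dz'\;.
\]
Where $d(z,z')>4r$, the integrand is bounded, and it tends to $0$ pointwise by continuity of $k$ off the diagonal. The remaining region has volume $O(r^n)$. There, (b) gives $|\eta_z(k\eta_{z'})|\lesssim1+\log(1/r)+\log\Lambda_{B_z}$. So $\Var_\mu Y_r\to0$ as $r\to0$. It follows that $\gamma\int h\psi\,dx$ is the $L^2$ limit of the centered variables $\int h(z)\log m(B_z)\,dz$, which are functions of $m$. \qed

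\end{document}
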